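# Tensor ideals and endotrivial modules for algebraic supergroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every affine algebraic supergroup in characteristic zero, we classify the thick and the localizing tensor ideals and compute the Balmer spectrum. Its points come from odd elements with semisimple square. Its topology is controlled by tori and is in general finer than the Zariski topology. As an application, we determine the endotrivial modules for all basic classical Lie superalgebras. This extends and corrects Talian's classification for $\mathfrak{gl}(m|n)$.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$. Let $G$ be an affine algebraic supergroup with even group $G_0$ and Lie superalgebra $\mathfrak g$. Modules are rational supermodules, and $\operatorname{rep}G$ denotes the finite-dimensional ones.

We call $G$ *quasireductive* if $G_0$ is reductive. In that case projectives and injectives coincide, and there are stable categories $\operatorname{stab}G\subset\operatorname{Stab}G$ of finite-dimensional and of all modules. The two basic problems about these tensor categories are to classify their ideals and their invertible objects. The latter are the *endotrivial* modules, those with $M\otimes M^*\cong k\oplus(\text{projective})$.

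### Previous results

* Boe, Kujawa and Nakano [BKN] computed the Balmer spectrum for $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(2|2n)$ and their detecting subalgebras. The case of finite supergroup schemes is also known; see [Sh].
* Hamil and Nakano [HN] classified localizing ideals for detecting subalgebras and computed the spectrum in type A. Their general results, and the sequel [H], assume a splitting subalgebra with central even part. They also assume that closed sets can be realized as supports.
* Projectivity criteria for various simple types appear in [DS, SS, SV]. A criterion for all quasireductive supergroups, by Pevtsova, Serganova and Sherman, is announced in [SSV].
* Talian classified endotrivial modules for detecting subalgebras [T1] and stated a classification for $\mathfrak{gl}(m|n)$ [T2]. Entova-Aizenbud, Serganova and Sherman [ESS] developed a Green correspondence and studied defect one in detail.

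### New results

Regard $V=\mathfrak g_{\bar1}$ as an ordinary affine space and put $x^2=\frac12[x,x]$. Call $x\in V$ *homological* if $x^2$ is semisimple. Each homological $x$ gives a Duflo–Serganova tensor functor $DS_x$ (§2.3). For a torus $T\subset G_0$ put
$$V_T=\{x\in V^T: x^2\in\operatorname{Lie}T\}.$$
The union of these closed subvarieties is the set $V^{hom}$ of homological elements.

A *cone* is a subset of $V$ stable under $G_0$ and nonzero scalars. A cone in $V^{hom}$ is **torally closed** if it meets every $V_T$ in a Zariski closed set. These cones are the closed sets of a topology on $V^{hom}$. Let $X_G$ be the associated sober space, whose points are the irreducible torally closed cones.

**Theorem A.** *Let $G$ be any affine algebraic supergroup over $k$.*

1. *The localizing tensor ideals of the homotopy category of injectives $K(\operatorname{Inj}G)$ correspond bijectively, via Duflo–Serganova support, to the subsets of $X_G$.*
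2. *The Balmer spectrum of $D^b(\operatorname{rep}G)$ is homeomorphic to $X_G$, which is noetherian. The sets $\operatorname{supp}M=\{x\in V^{hom}:DS_xM\ne0\}$, for $M\in D^b(\operatorname{rep}G)$, are exactly the torally closed cones. Thick tensor ideals correspond to specialization-closed subsets of $X_G$.*

This covers the orthosymplectic, exceptional, queer and periplectic types, as well as all non-quasireductive supergroups. By Deligne's theorem [D], every finitely generated symmetric tensor category $\mathcal C$ of moderate growth over $k$ satisfies $\operatorname{rep}G=\mathcal C\oplus\Pi\mathcal C$ for some $G$. So Theorem A also computes the spectrum of $D^b(\mathcal C)$.

The Zariski topology would give the wrong answer. In $\mathfrak{gl}(2|2)$, let $x_t$ have off-diagonal blocks $\begin{pmatrix}1&0\\0&0\end{pmatrix}$ and $\begin{pmatrix}t^2&t\\t&1\end{pmatrix}$. Every $x_t$ is homological, but $DS_{x_t}(k^{2|2})\neq0$ exactly when $t\ne0$.

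A quasireductive subgroup $H\subset G$ is *splitting* if $k$ is a summand of the $G$-module $k[G/H]$.

**Corollary B.** *Let $G$ be quasireductive.*

1. *A module $M$ is projective if and only if $DS_xM=0$ for all nonzero homological $x$ over all extension fields. For finite-dimensional $M$, $k$-points suffice, and $M$ is endotrivial if and only if all these $DS_xM$ are one-dimensional.*
2. *The spectrum of $\operatorname{stab}G$ is $X_G\setminus\{0\}$. Its subsets classify the localizing tensor ideals of $\operatorname{Stab}G$.*
3. *If $H$ is splitting, then $X_H\to X_G$ is a topological quotient map.*

Write $\mathcal E(G)$ for the group of stable classes of endotrivial modules, and $\widehat G$ for the character group.

**Theorem C.** *Let $k=\mathbb C$ and let $G_0$ be connected reductive. Let $\mathfrak g$ be $\mathfrak{gl}(m|n)$, $\mathfrak{sl}(n|n)$ with $n\ge2$, or a simple basic classical Lie superalgebra, of defect $d\geq1$.*

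1. *If $d\ge2$, then $\mathcal E(G)=\widehat G\times\mathbb Z\times\mathbb Z/2$, generated by characters, the syzygy $\Omega k$ and the parity shift $\Pi k$.*
2. *If $d=1$, then $\mathcal E(G)\cong\widehat N\times\mathbb Z\times\mathbb Z/2$, where $N$ is the normalizer defined in §7. If $G_0$ is semisimple, then $\widehat N=\mathbb Z/2$. If $G=GL(m|1)$ with $m\ge2$, then $\widehat N=\mathbb Z^2$, whereas $\widehat G=\mathbb Z$.*

The main theorem of [T2] asserts that characters, $\Omega k$ and $\Pi k$ generate for every $\mathfrak{gl}(m|n)$. This fails for $\mathfrak{gl}(m|1)$ with $m\geq2$. The natural module of $\mathfrak{gl}(2|1)$ is a counterexample (see the end of §7).

### Method

We construct complexes of $G$-modules from equivariant sheaves on $V$, using a curved form of Koszul duality (compare [P]). Theorem A(1) then follows the residue-field strategy of Neeman [N1]. The topology requires a further argument (§5), modeled on the localization theorem in equivariant cohomology.

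## 2. Preliminaries

### 2.1. Points

The letter $K$ denotes an algebraically closed extension of $k$. For $x\in V(K)$, let $A_x\subset (G_0)_K$ be the smallest closed subgroup whose Lie algebra contains $x^2$. It fixes $x$, because $[x^2,x]=0$. It is a torus if $x$ is homological, and otherwise it is the product of a torus and $\mathbb G_a$.

Let $\Gamma=G_0\times\mathbb G_m$ act on $V$, with $V^*$ of weight one. Let $Z(x)$ be the smallest Zariski closed cone, defined over $k$, that contains $x$. Such cones are called *$\Gamma$-irreducible*; they are those whose components are permuted transitively. A constructible cone contains $x$ if and only if it contains a dense open subset of $Z(x)$.

By Rosenlicht's theorem [PV], a $\Gamma$-irreducible $Z$ has a dense open stable subset $Z^\circ$ with a geometric quotient $Z^\circ\to Z^\circ/\Gamma$. Every $x$ with $Z(x)=Z$ maps to the generic point of this quotient. Hence any two such points are $\Gamma$-conjugate over a common extension field.

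**Lemma 2.1.** *Torally closed cones are constructible and satisfy the descending chain condition. For homological $x\in V(K)$, let $[x]$ be the smallest one containing $x$. The cones $[x]$ are exactly the points of $X_G$, and $[x]=[y]$ if and only if $Z(x)=Z(y)$.*

*Proof.* Every torus of $(G_0)_K$ is conjugate to one defined over $k$. So the constructible subset $V^{hom}$ of the scheme $V$ is covered by the constructible sets $G_0V_T$. By compactness of the constructible topology, finitely many suffice. This gives the first assertion.

The cone $[x]$ is irreducible by minimality, and its Zariski closure is $Z(x)$. Conversely, let $C$ be an irreducible torally closed cone. Its Zariski closure is $\Gamma$-irreducible, say $Z(x)$, and then $x\in C$. Choose a dense open cone $O\subset Z(x)$ contained in $[x]$. Then $C=[x]\cup(C\setminus O)$, so $C=[x]$. ∎

### 2.2. Complexes

A *complex* is a $\mathbb Z$-graded module with an odd square-zero endomorphism $d$ of degree one that supercommutes with the action. Signs are governed by parity alone. Applying $\Pi^n$ in degree $n$ recovers the usual convention. We write $\langle n\rangle$ for the grading shift.

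By Krause [K, §2], $\mathcal T=K(\operatorname{Inj}G)$ is compactly generated, and injective resolution identifies $D^b(\operatorname{rep}G)$ with its compact objects. For a bounded complex $C$ of finite-dimensional modules, morphisms from its resolution to $X\in\mathcal T$ are computed by $\operatorname{Hom}^\bullet_G(C,X)$. The category $\mathcal T$ is tensor triangulated, with unit an injective resolution $ik$ of $k$, and its compact objects are dualizable.

We regard any complex $X$ as the object $X\otimes ik$ of $\mathcal T$. This respects sums, tensor products and homotopies. Short exact sequences give triangles, and quasi-isomorphisms of bounded-below complexes give isomorphisms.

*A filtered colimit of complexes $X_i$ lies in the localizing subcategory generated by the $X_i$.* Indeed, the bar construction $\operatorname{hocolim}X_i$ has a countable filtration whose layers are sums of shifts of the $X_i$. Its map to the colimit is an isomorphism in $\mathcal T$, because $\operatorname{Hom}^\bullet_G(C,-\otimes ik)$ commutes with filtered colimits.

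### 2.3. Duflo–Serganova functors

For homological $x\in V(K)$ and a complex $X$, we have $(d+x)^2=x^2$ on $X_K=\bigoplus_n X^n\otimes K$. Following [DS, GHSS], define the super vector space
$$DS_xX=H\big(X_K^{A_x},\,d+x\big).$$
On the $A_x$-stable complement of the invariants, $h=(d+x)/2x^2$ satisfies $[d+x,h]=1$. Together with the Künneth formula, this gives $DS_x(X\otimes Y)=DS_xX\otimes_K DS_xY$.

The functor $DS_x$ is homotopy invariant, has long exact sequences and commutes with filtered colimits. It kills bounded acyclic complexes, hence also bounded-below acyclic ones, which are unions of their truncations. So $DS_x(X\otimes ik)=DS_xX$.

By §2.1, vanishing of $DS_xX$ depends only on $p=[x]$; scalars are absorbed by rescaling the grading. We write $DS_p$ for $DS_x$ with any representative $x$, and set
$$\operatorname{Supp}X=\{p\in X_G:DS_pX\ne0\}.$$

**Lemma 2.2.** *For $M\in D^b(\operatorname{rep}G)$, the cone $\operatorname{supp}M$ is torally closed, and $\operatorname{Supp}M=\{p:p\subset\operatorname{supp}M\}$.*

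*Proof.* Decompose $M=\bigoplus M_\mu$ under a torus $T$. For $x\in V_T(K)$, we have $DS_xM\ne0$ if and only if some $\mu$ satisfies $\mu(x^2)=0$ and $2\operatorname{rank}(d+x)|_{M_\mu}<\dim M_\mu$. This is a closed condition defined over $k$. ∎

## 3. Curved modules

Let $S=k[V]$, a purely even graded algebra. Let $x_i$ and $\xi_i$ be dual bases of $V$ and $V^*$. On a graded $G_0$-equivariant $S$-supermodule $E$, define
$$\omega=\tfrac12\sum_{i,j}\xi_i\xi_j\,\rho_E([x_i,x_j]).$$
On $S$ itself this is the vector field $x\mapsto\pm[x^2,x]$, which is zero. Hence $\omega$ is always $S$-linear.

A **curved module** is such an $E$ with an odd, equivariant, $S$-linear endomorphism $D$ of degree one satisfying $D^2=\omega$. Curved modules form an abelian category. For a closed cone $Z$, the ring $k[Z]$ with $D=0$ is an example. If $X$ is a complex of $G$-modules, then $X\otimes E$ is a curved module with operator $d+\sum x_i\otimes\xi_i+D$.

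Apply this construction to the right regular representation, and put
$$\Psi(E)=(k[G]\otimes E)^{G_0}.$$
The operator $\omega$ kills invariants, so $\Psi(E)$ is a complex of $G$-modules under left translation.

We have $k[G]\cong\Lambda V^*\otimes k[G_0]$, equivariantly for right translation by $G_0$ [M]. Thus $\Psi(E)\cong\Lambda V^*\otimes E$. The functor $\Psi$ is exact and preserves sums, filtered colimits and homotopies. The tensor identity for the regular representation gives
$$X\otimes\Psi(E)\cong\Psi(X\otimes E).\tag{1}$$

**Lemma 3.1.** *Let $x\in V(K)$ be homological, and regard $K$ as an $S$-module through $x$.*

1. *$DS_x\Psi(E)$ has a finite filtration whose associated graded is naturally a subquotient of $\operatorname{Tor}^S_*(E,K)$. In particular, for homogeneous $\lambda\in S^{G_0}$, the operator $\lambda-\lambda(x)$ is nilpotent on it.*
2. *Suppose $E$ has a $G_0$-invariant element $1$ with $D1=0$, and an $S$-linear map $\epsilon:E\to K$ with $\epsilon D=0$ and $\epsilon(1)=1$. Then $DS_x\Psi(E)\ne0$.*

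*Proof.* Filter $k[G]$ by powers of the ideal generated by odd functions. Odd vector fields lower this finite filtration by at most one. At the identity, the left and right actions of an element of $V$ differ by a sign. So on the associated graded $\Lambda V^*\otimes E_K$, the total differential induces, up to sign, the Koszul differential
$$\sum_i\iota(x_i)\otimes(\xi_i-\xi_i(x)).$$
Taking $A_x$-invariants is exact, and (1) follows.

For (2), evaluate at the identity of $G$ and apply $\epsilon$. This functional kills boundaries and is nonzero on the cycle $1\otimes1$. ∎

Taking $x=0$ shows that $k\to\Psi(S)$ is a quasi-isomorphism, so $\Psi(S)$ is the unit of $\mathcal T$. It also shows that the bounded-below complex $\Psi(k[Z])$ has finite-dimensional cohomology. Using both parts of the lemma, we get
$$\Psi(k[Z])\text{ is compact, with }\operatorname{supp}\Psi(k[Z])=Z\cap V^{hom}.\tag{2}$$

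Now let $x\in V(K)$ be arbitrary. Let $W$ be an $A_x$-supermodule with an odd equivariant operator $D_W$ such that $D_W^2=x^2$. Put
$$I_x(W)=\operatorname{Ind}_{A_x}^{\Gamma_K}W,$$
with $S$ acting through the orbit map of $x$. Let $u$ be the degree-one coordinate on $\mathbb G_m$. Differentiating $\varphi(ga)=a^{-1}\varphi(g)$ gives $(\omega\varphi)(g)=u^2x^2\varphi(g)$. So $D=uD_W$ makes $I_x(W)$ a curved module over $k[Z(x)]$. It is contractible whenever $W$ is.

For homological $x$, put $\kappa_x=\Psi(I_x(K))$.

**Lemma 3.2.** *For every complex $X$, we have $X\otimes\kappa_x\cong DS_x(X)\otimes_K\kappa_x$. Moreover $\operatorname{Supp}\kappa_x=\{[x]\}$.*

*Proof.* The tensor identity gives $X\otimes I_x(K)\cong I_x(X_K,d+x)$. The pair $(X_K,d+x)$ is the direct sum of $(DS_xX,0)$ and a contractible pair. Now apply (1).

Evaluation at $1\in\Gamma$ and Lemma 3.1(2) give $DS_x\kappa_x\ne0$. Therefore $DS_y\kappa_x=0$ if and only if $\kappa_x\otimes\kappa_y=0$, which is symmetric in $x$ and $y$. If $[x]\neq[y]$, we may thus assume $y\notin Z(x)$. Then $DS_y\kappa_x=0$ by Lemma 3.1(1). ∎

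## 4. Localizing ideals

**Proposition 4.1.** *The localizing ideal $\mathcal L$ generated by the objects $\kappa_x$ is all of $\mathcal T$.*

*Proof.* We show by noetherian induction on closed cones $Z$ that $\Psi(E)\in\mathcal L$ for every curved $k[Z]$-module $E$. The case $E=S$ gives the proposition.

If $Z=Z_1\cup Z_2$ with both cones smaller, use the submodule $I(Z_1)E$ and its quotient. So assume $Z$ is $\Gamma$-irreducible. The complex $\Psi(E)$ is a module over the differential graded algebra $\Psi(k[Z])$, so it is a retract of $\Psi(k[Z])\otimes\Psi(E)$. It therefore suffices to treat $E=k[Z]$.

*Step 1: we may work generically.* Suppose $E$ vanishes at the generic points of $Z$. It is the union of its finitely generated curved submodules. Each of these is killed by a power of the ideal of a smaller cone. By induction and §2.2, $\Psi(E)\in\mathcal L$.

Consequently, if a bounded sequence of curved $k[Z]$-modules is a generically exact complex, and $\Psi$ sends all but one of its terms into $\mathcal L$, then it sends the remaining term into $\mathcal L$.

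*Step 2: passage to one orbit.* Let $K$ be an algebraic closure of $k(Z^\circ/\Gamma)$, and let $Y$ be the geometric generic fiber of $Z^\circ\to Z^\circ/\Gamma$. Choose $x\in Y(K)$ with stabilizer $H$, so that $Y=\Gamma_K/H$.

The ring of functions on the generic fiber agrees generically with $k[Z]$. It is a summand of its scalar extension $\mathcal O(Y)=\operatorname{Ind}_H^{\Gamma_K}K$. So it suffices to treat the latter, with $D=0$. The morphism $Y\to Z^\circ$ is affine, so $\operatorname{Ind}_H^{\Gamma_K}$ takes exact sequences to generically exact ones.

The group $A=A_x$ is normal in $H$, since $H$ preserves the line through $x^2$. In characteristic zero, an affine algebraic group has cohomological dimension at most the dimension of its unipotent radical. Hence $K$ has a finite injective resolution over $H/A$. Its terms are summands of sums of copies of $K[H/A]$.

After induction, these terms are summands of sums of copies of $I_x(K)$, and are curved modules with $D=0$. By Step 1, it suffices to show that $\Psi(I_x(K))\in\mathcal L$. If $x$ is homological, this holds by definition.

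*Step 3: non-homological orbits.* Otherwise $A$ has a quotient $\mathbb G_a$. On $R=K[\mathbb G_a]$, the operator $x^2$ is surjective with kernel $K$. Put
$$W=R\oplus\Pi R,\qquad D_W(a,b)=(b,x^2a).$$
Then $K\subset W$. Both $W$ and $W/K$ are contractible, since in each case one component of $D_W$ is an isomorphism. The sequence
$$0\to I_x(K)\to I_x(W)\to I_x(W/K)\to0$$
is generically exact, because $H/A$ is affine and so $\operatorname{Ind}_A^H$ is exact. Step 1 completes the proof. ∎

**Proof of Theorem A(1).** By Proposition 4.1, an object $X$ generates the same localizing ideal as the objects $X\otimes\kappa_x$. By Lemma 3.2, this is the ideal generated by those $\kappa_x$ with $[x]\in\operatorname{Supp}X$. So each localizing ideal is determined by the union of the supports of its objects. Every subset occurs, since $\operatorname{Supp}\kappa_x=\{[x]\}$. ∎

In particular, an object with empty support is zero.

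## 5. The spectrum

Supports of compact objects are closed under finite intersections. By Lemmas 2.1 and 2.2, each $p\in X_G$ therefore lies in a smallest one. Write $q\le p$ if $q$ belongs to this smallest support.

By (2), if $q<p$ then the Zariski closure of $q$ is strictly contained in that of $p$. So $\le$ is a partial order with chains of bounded length. Our goal is to prove that $q\le p$ implies $q\subset p$.

We use finite localization [BF, N2]. A set of compact objects, with union of supports $W$, gives a triangle $e_W\to\mathbf 1\to f_W$ with the following properties:

* $e_W$ lies in the localizing ideal they generate, and $f_W$ annihilates them. Hence $\operatorname{Supp}e_W=W$ and $\operatorname{Supp}f_W=X_G\setminus W$.
* $\operatorname{Hom}(e_W\otimes X,f_W\otimes X')=0$ for all $X,X'$.
* If $X$ is a retract of $f_W\otimes N$ with $N$ compact, then $X\oplus\Sigma X\cong f_W\otimes N_1$ for some compact $N_1$.

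### 5.1. Immediate specializations

The following lemma is formal; compare [Sa].

**Lemma 5.1.** *Suppose $q<p$ with no point strictly between them. There is an object $\gamma$ with support $\{q\}$ having the following property. If $Q$ is compact, $DS_pQ\neq0$, and $\theta:Q\to Q\langle n\rangle$ is invertible under $DS_p$, then $\gamma\otimes\theta\ne0$.*

*Moreover, there is a nonzero morphism from an object with support $\{p\}$ to an object with support $\{q\}$.*

*Proof.* Put $f=f_{\{r:\,r\not\ge q\}}$ and $\gamma=e_{\{r:\,r\le q\}}\otimes f$. Choose a compact $M$ with support $\{r:r\le p\}$, and put $N=M\otimes Q$. In the triangle
$$\gamma\otimes N\to f\otimes N\xrightarrow{\pi}N'\to\Sigma\gamma\otimes N,$$
the object $N'$ has support $\{p\}$.

The object $N'$ cannot be a retract of a shift of $f\otimes N$. Otherwise the third property above would give a compact object whose support contains $p$ but not $q$. In particular, the connecting morphism is nonzero. Taking $Q=\mathbf 1$ gives the last assertion.

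Suppose $\gamma\otimes\theta=0$. Then the map induced by $\theta$ on $f\otimes N$ factors as $s\pi$, with $s:N'\to f\otimes N\langle n\rangle$. The composite $\pi s$ is invertible under $DS_p$, so its cone has empty support. Thus $\pi s$ is invertible, which makes $N'$ a retract. This is a contradiction. ∎

### 5.2. The localization argument

**Proposition 5.2.** *Suppose $q\not\subset p$ and $\operatorname{Supp}\gamma=\{q\}$. Then there are a compact $Q$ with $DS_pQ\ne0$ and a morphism $\theta:Q\to Q\langle n\rangle$, invertible under $DS_p$, such that $\gamma\otimes\theta=0$.*

*Proof.* Write $q=[x]$ and $p=[y]$. After conjugating, we may assume $A_y=T_K$ for a torus $T\subset G_0$. The set $C=p\cap V_T$ is Zariski closed, contains $y$, and is stable under scalars and the centralizer of $T$. By hypothesis, $x\notin G_0C$.

*Step 1: a variety with a solvable group action.* Embed $G_0$ in a general linear group $L$. Choose a cocharacter $\nu$ of $T$ with $\mathfrak g^\nu=\mathfrak g^T$. Let $P\subset L$ be the parabolic subgroup with nonnegative $\nu$-weights, and let $U^-$ be the opposite unipotent radical.

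Choose Borel subgroups $B_1\subset G_0$ and $B_2\subset P$ containing $T$. Put $B=B_1\times B_2$, with unipotent radical $U$. Embed $T$ diagonally in $B$, inside a maximal torus $T'$. Let $B$ act on $L\times V$ by
$$(b_1,b_2)(h,z)=(b_1hb_2^{-1},b_1z).$$
Let $Y$ be the closure of $B\cdot(\{1\}\times C)$. Its coordinate ring is graded by scaling $z$.

The formula $a(h,z)=(z^2,h^{-1}z^2h)$ defines an equivariant map $a:Y\to\operatorname{Lie}B$. Its value at each point lies in the infinitesimal stabilizer of that point. Its image $\tau$ in $\operatorname{Lie}(B/U)$ takes values in $\operatorname{Lie}T$. All of these assertions can be checked on the dense subset.

We claim that
$$(h,z)\in Y^T\ \Longrightarrow\ z\in C.\tag{3}$$
The connected solvable group $B_1$ equals $(B_1\cap U^-)(B_1\cap P)$. The second factor maps $C$ into $C+V_{>0}$, where $V_{>0}$ is the sum of the positive $\nu$-weight spaces. So the intersection of $Y$ with the open set $U^-P\times V$ lies in the relatively closed set
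$$\{(vw,vz):v\in B_1\cap U^-,\ w\in P,\ z\in C+V_{>0}\}.$$
At a $T$-fixed point we have $h\in P$. Hence $v=1$ and $z\in(C+V_{>0})\cap V^T=C$. This proves (3).

*Step 2: pushforward.* A *curved $Y$-module* is a graded $B$-equivariant $k[Y]$-supermodule with an operator $D$ as in §3, where now $D^2$ is the action of $a\in k[Y]\otimes\operatorname{Lie}B$.

Let $\Omega^\bullet$ be the de Rham complex of the affine space $B/T'$. It is a finite injective resolution of the trivial $B$-module. For a curved $Y$-module $E$, Cartan's formula shows that $E\otimes\Omega^\bullet$, with operator $D+d_{dR}+\iota(a)$, is again curved. Put
$$\pi_*E=(k[G_0]\otimes E\otimes\Omega^\bullet)^B.$$
Here $B$ acts on $G_0$ by right translation through $B_1$, and $S$ acts through the map
$$G_0\times Y\to V,\qquad(g,h,z)\mapsto gz.$$
On $B$-invariants, the action of $a$ on $E\otimes\Omega^\bullet$ equals the left action of $\operatorname{Ad}(g)z^2=(gz)^2$. So $\pi_*E$ is a curved module in the sense of §3. The functor $\pi_*$ is exact and preserves homotopies.

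*Step 3: the object $Q=\Psi\pi_*k[Y]$.* The map $(g,h,z)\mapsto(gB_1,ghB_2,gz)$ identifies $(G_0\times Y)/B$ with a closed subvariety of $G_0/B_1\times L/B_2\times V$. This subvariety is projective over $V$. The cohomology $\mathcal H$ of $(\pi_*k[Y],d_{dR})$ is the cohomology of its structure sheaf, so $\mathcal H$ is finitely generated over $S$.

Filter $Q$ by the sum of the $\Lambda V^*$-degree and the $k[Y]$-degree. This filtration is finite in each cohomological degree. The associated graded differential is the sum of the Koszul differential and $d_{dR}$. Thus
$$\dim H^*(Q)\le\dim\operatorname{Tor}^S_*(\mathcal H,k)<\infty.$$
Since $Q$ is bounded below, it is compact.

Next, evaluate at $g=1$, at $(1,y)\in Y$, and at the base point of $B/T'$, sending forms of positive degree to zero. This functional kills the image of $D$, because $a(1,y)\in\operatorname{Lie}T'_K$. By Lemma 3.1(2), $DS_yQ\ne0$.

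*Step 4: dévissage.* Call a curved $Y$-module $E$ *good* if some homogeneous $\lambda\in S^{G_0}$ with $\lambda(y)\neq0$ acts as zero on $\gamma\otimes\Psi\pi_*E$. If two terms of a short exact sequence are good, so is the third: multiply the two functions.

We prove that every $E$ is good. For $E=k[Y]$, multiplication by $\lambda$ is then the required $\theta$, by Lemma 3.1(1).

Use noetherian induction on a closed $B\times\mathbb G_m$-stable subset $Y'\subset Y$, with ideal $I$, such that each element of $E$ is killed by a power of $I$. By splitting off the sections supported on one component, we may assume $Y'$ is irreducible.

Let $f\in k[Y]$ be homogeneous and restrict to a nonzero $B$-semi-invariant on $Y'$. Then $E_f$ is a curved $Y$-module. The kernel and cokernel of $E\to E_f$ are good by induction. So it suffices to show that $E_f$ is good for one such $f$.

**Case 1: all semi-invariants on $Y'$ have weight trivial on $T$.** Then $T$ acts trivially on $k[Y']^U$. Rational $U$-invariants are quotients of regular ones, and they separate general $U$-orbits [PV]. Hence $T$ preserves a general $U$-orbit. The stabilizer in $TU$ of a point of that orbit surjects onto $T$, so it contains a conjugate of $T$.

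Thus the constructible stable set $U\cdot Y'^T$ is dense in $Y'$. By the Lie–Kolchin theorem we can choose $f$ with $Y'_f\subset U\cdot Y'^T$. By (3), the image of $G_0\times Y'_f$ in $V$ lies in $G_0C$, and so it misses $x$.

As an $S$-module, $\pi_*E_f$ is a summand of $k[G_0]\otimes E_f\otimes\Lambda(\operatorname{Lie}B/\operatorname{Lie}T')^*$. The latter is a union of modules over nilpotent thickenings of $G_0\times Y'_f$, so its Tor groups at $x$ vanish. By Lemma 3.1, $\gamma\otimes\Psi\pi_*E_f$ has empty support. It is therefore zero, and $E_f$ is good.

**Case 2: some $f$ has a weight $\chi$ that is nontrivial on $T$.** We adjoin a logarithm of $f$. On $R_n=(k[Y]/I^n)_f$, the finite series
$$c(b)=\log\big(\chi(b)^{-1}(bf)/f\big)$$
is a regular additive cocycle of $B$. Since $a$ kills $f$, the derivative of $c$ along $a$ is $-\chi(\tau)$.

Define a curved $Y$-module $R_n\oplus R_n\ell\oplus R_n\eta$, with $\ell$ even of degree zero and $\eta$ odd of degree one, by
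$$b\ell=\ell+c(b),\quad b\eta=\eta,\quad D1=0,\quad D\ell=\eta,\quad D\eta=-\chi(\tau).$$
These modules are compatible as $n$ varies. Tensoring them with the $I^n$-torsion submodules of $E_f$ and taking the union gives a curved module
$$\widetilde E=E_f\oplus \ell E_f\oplus \eta E_f.$$
The quotient $\widetilde E/E_f$ is contractible, so the inclusion $E_f\to\widetilde E$ becomes an isomorphism under $\Psi\pi_*$. Multiplication by $-\eta$ is a null-homotopy of $\chi(\tau)$ times this inclusion. Hence $\chi(\tau)$ acts as zero on $\Psi\pi_*E_f$.

Finally, choose a finite-dimensional $G_0$-module having $\chi|_T$ as a weight. Let $\mu_1,\dots,\mu_r$ be its nonzero $T$-weights, with multiplicity. Let $\lambda(z)$ be the $r$-th elementary symmetric function of the eigenvalues of $z^2$ on this module. Then $\lambda\in S^{G_0}$, and $\lambda(y)\ne0$ because $A_y=T_K$. On $Y$ we have $\lambda=\prod\mu_j(\tau)$, a product of invariant functions that includes $\chi(\tau)$. So $E_f$ is good. ∎

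**Proof of Theorem A(2).** By Lemma 5.1 and Proposition 5.2, if $q<p$ with nothing between them, then $q\subset p$. Since chains have bounded length, $q\le p$ always implies $q\subset p$. So every irreducible torally closed cone is the support of a compact object. Taking direct sums, the same holds for every torally closed cone.

Suppose the support of a compact object $N$ lies in the union of the supports of a thick ideal $\mathcal J$. By Theorem A(1), $N$ lies in the localizing ideal generated by $\mathcal J$. The compact objects of that ideal are exactly $\mathcal J$ [N2], so $N\in\mathcal J$.

Thus thick ideals correspond to the specialization-closed subsets of the noetherian sober space $X_G$. By [B, Theorem 5.2], such a classifying support datum is the Balmer spectrum, via $p\mapsto\ker DS_p$. ∎

## 6. Proof of Corollary B

(1) We have $k[G]=\Psi(k[G_0])$, where $V^*$ acts by zero on $k[G_0]$. By Lemma 3.1, $DS_x$ kills injective modules for $x\neq0$.

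Conversely, suppose $\operatorname{Supp}M\subset\{0\}$. Let $t$ be an acyclic complex of injectives with $Z^0(t)=k$. Since $DS_0t=0$, the complex $M\otimes t$ has empty support and is contractible. Its module of cycles $M$ is therefore injective.

For finite-dimensional $M$, $k$-points suffice by Lemma 2.2. If every $DS_xM$ with $x\ne0$ is a line, then the kernel of $M^*\otimes M\to k$ is projective, so $M$ is endotrivial. The converse is clear.

(2) The category $\operatorname{Stab}G$ is equivalent to the ideal of acyclic complexes in $\mathcal T$ [K]. These are the objects whose support omits $0$. The category $\operatorname{stab}G$ is the quotient of $D^b(\operatorname{rep}G)$ by the perfect complexes, which form the thick ideal with support $\{0\}$. Now apply Theorem A.

(3) Restriction $K(\operatorname{Inj}G)\to K(\operatorname{Inj}H)$ is faithful, because $X$ is naturally a summand of $\operatorname{Ind}\operatorname{Res}X$. In particular $\operatorname{Res}\kappa_x\ne0$, so the continuous map $X_H\to X_G$ is surjective.

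Let $q$ be an immediate specialization of $p$. The nonzero morphism in Lemma 5.1 stays nonzero on restriction. Apply the vanishing of $\operatorname{Hom}(e_W\otimes-,f_W\otimes-)$, with $W$ the specialization closure of the preimage of $p$. It shows that some point over $p$ specializes to a point over $q$.

Hence a subset of $X_G$ with closed preimage is specialization-closed. It is also constructible, being given by the $G_0$-saturation of a constructible cone. So it is closed. ∎

Note that by (1), a map of modules that is invertible under every $DS_x$ with $x\ne0$ is a stable isomorphism.

## 7. Proof of Theorem C

Choose a maximal set $\beta_1,\dots,\beta_d$ of mutually orthogonal, linearly independent isotropic roots. In types A and $\mathfrak{osp}$ take $\beta_i=\varepsilon_i-\delta_i$. For $\mathfrak{sl}(n|n)$ and $\mathfrak{psl}(n|n)$ use the root vectors of $\mathfrak{gl}(n|n)$, with $d=n$.

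Let $e_i,f_i$ be root vectors for $\pm\beta_i$, and put $h_i=[e_i,f_i]$. Let $T$ be the smallest torus whose Lie algebra contains all $h_i$. The *defect subgroup* $F$ has even part $T$, which is central in $F$, and odd part $\mathfrak f_{\bar1}=\operatorname{span}(e_i,f_i)$. We use the theorem of Serganova–Sherman and Serganova–Vaintrob that **$F$ is splitting in $G$** [SS, §3; SV].

Let $N=N_G(T)$. The root systems show that $\mathfrak n=\mathfrak g^T$ is spanned by the Cartan subalgebra, $\mathfrak f$, and a subalgebra $\mathfrak s$ commuting with $\mathfrak f$. Here $\mathfrak s$ is a semisimple Lie algebra (possibly zero) or $\mathfrak{osp}(1|2r)$.

So $F$ is normal in $N$, and $N/F$ has semisimple representation theory. A nonzero odd element of $\mathfrak{osp}(1|2r)$ has nonzero nilpotent square. Hence the homological elements of $\mathfrak n$ are exactly those of $\mathfrak f_{\bar 1}$.

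**Lemma 7.1.** $\mathcal E(N)=\widehat N\times\langle\Omega k\rangle\times\langle\Pi k\rangle\cong\widehat N\times\mathbb Z\times\mathbb Z/2$.

*Proof.* We first treat $F$, where the result is due to Talian [T1]. Let $M$ be endotrivial. Taking $x\in\mathfrak f_{\bar1}$ with $A_x=T$ shows that $\dim M^T$ is odd. So $M^T$ accounts for all of $DS_yM$ for every $y\neq0$, and its complement is projective. We may thus assume $M=M^T$.

On $\mathbb P(\mathfrak f_{\bar1})$, consider the complex with terms $M\otimes\mathcal O(j)$ and differential $\sum x_i\xi_i$. The differential has constant rank, and the cohomology at $j=0$ is a line bundle. Its degree and parity define a homomorphism $\mathcal E(F)\to\mathbb Z\times\mathbb Z/2$. This maps $\langle\Omega k,\Pi k\rangle$ isomorphically onto the target.

Suppose the invariant of $M$ is trivial. For the cycles $\mathcal Z^j$ and boundaries $\mathcal B^j$, we have exact sequences
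$$0\to\mathcal Z^{-j}\to M\otimes\mathcal O(-j)\to\mathcal B^{1-j}\to0,\qquad 0\to\mathcal B^{-j}\to\mathcal Z^{-j}\to\mathcal O(-j)\to0.$$
For $j\ge1$, both $H^j(\mathcal O(-j))$ and $H^{j+1}(\mathcal O(-j))$ vanish. Descending induction gives $H^j(\mathcal B^{1-j})=0$ for $j\ge1$. Hence $M^F=H^0(\mathcal Z^0)\to H^0(\mathcal O)$ is onto. This gives a map $k\to M$ that is invertible under every $DS_y$ with $y\ne0$, so $M$ is stably trivial.

Now let $M$ be an $N$-module with $M|_F=k\oplus(\text{projective})$. The vectors of $M^F$ that vanish in every $DS_yM$, $y\ne0$, form an $N$-stable hyperplane. By semisimplicity it has a complement $\chi$, and $\chi\to M$ is a stable isomorphism. Distinct characters are not stably isomorphic, since they are simple and non-projective. ∎

The next lemma is a variant of the localization theorem of [SS2]. The reduction to $N$ that it yields is a form of the Green correspondence studied in [ESS].

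**Lemma 7.2.** *Let $0\ne x\in\mathfrak f_{\bar1}(K)$, and suppose that $A_x=T_K$ or $d=1$. For every $\chi\in\widehat N$, evaluation $\operatorname{Ind}_N^G\chi\to\chi$ is invertible under $DS_x$.*

*Proof.* Work over $K$. Let $o$ be the base point of $G_0/N_0$, and put $Z=\{gN_0:g^{-1}x\in\mathfrak n_{\bar1}\}$.

If $A_x=T$, then $g^{-1}x\in\mathfrak n_{\bar1}$ forces $g^{-1}Tg\subset T$. So $Z=\{o\}$. In this case let $\nu$ be the trivial cocharacter.

Otherwise $d=1$ and we may assume $x=e_1$, an extreme weight vector for $G_0$. Any conjugate of $x$ in $\mathfrak n_{\bar1}$ is a multiple of $e_1$ or $f_1$. If $f_1$ occurs, a Weyl group element sends $\beta_1$ to $-\beta_1$, and this element normalizes $T$. So $Z$ is the orbit of $o$ under the parabolic subgroup stabilizing $Ke_1$. Its Levi subgroup has roots orthogonal to $\beta_1$, and hence lies in $N_0$. A cocharacter $\nu$ defining this parabolic therefore contracts $Z$ to $o$.

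In both cases $DS_x(\mathfrak g/\mathfrak n)=0$, since $\mathfrak g/\mathfrak n$ has no $T$-invariants. In the second case a contraction is given by $f_1/h_1$.

Let $I=\operatorname{Ind}_N^G\chi$, and let $\mathfrak m\subset K[G/N]$ be the ideal of $o$. Then $\mathfrak m^nI/\mathfrak m^{n+1}I=S^n(\mathfrak g/\mathfrak n)^*\otimes\chi$. So the transition maps of the system $\{DS_x(\mathfrak m^nI)\}_{n\ge1}$ are isomorphisms. It remains to show that, in each $\nu$-weight, sufficiently long composites of these maps vanish.

Filter by the odd ideal as in Lemma 3.1. Then $\operatorname{gr}I$ is the Koszul complex on $G_0/N_0$ of a section with zero set $Z$. Its homology $\mathcal H$ is finitely generated and supported on $Z$. Let $\mathfrak m_0$ be the ideal of $o$ in $K[G_0/N_0]$. Since $\nu$ contracts $Z$ to $o$, each weight space of $\mathfrak m_0^n\mathcal H$ is zero for large $n$.

Apply the Artin–Rees lemma to cycles and boundaries. It shows that long composites vanish, in each weight, in the system $H(\mathfrak m_0^n\operatorname{gr}I)$. The same holds for the cofinal system $H(\operatorname{gr}\mathfrak m^nI)$. The filtrations have bounded length, so it holds for $DS_x(\mathfrak m^nI)$. Thus $DS_x(\mathfrak mI)=0$. ∎

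**Restriction $\mathcal E(G)\to\mathcal E(N)$ is injective.** Suppose $M|_N=k\oplus(\text{projective})$. The projection onto $k$ gives a $G$-map $M\to k[G/N]$. Compose it with a retraction $k[G/N]\to k$, which exists because $k[G/N]\subset k[G/F]$.

By Lemma 7.2, the composite is invertible under $DS_x$ when $A_x=T$. It is therefore nonzero on the summand $k$, and so it is a stable isomorphism over $F$. By Corollary B, it is a stable isomorphism over $G$.

**The case $d=1$.** Every point of $X_G$ is represented in $\mathfrak f_{\bar1}$, by Corollary B(3). So Lemma 7.2 shows that the maps
$$\operatorname{Ind}_N^G\chi\otimes\operatorname{Ind}_N^G\chi^{-1}\longrightarrow k[G/N]\longleftarrow k$$
are stable isomorphisms. Thus $\operatorname{Ind}_N^G\chi$ is invertible in $\operatorname{Stab}G$. It is therefore compact, and so stably isomorphic to a finite-dimensional module. This module is endotrivial and restricts stably to $\chi$. Hence $\mathcal E(G)\cong\mathcal E(N)$.

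For $GL(m|1)$ we have $N=GL(1|1)\times GL(m-1)$, so $\widehat N=\mathbb Z^2$.

If $G_0$ is semisimple, then $N_0$ has two components, and the second sends $\beta_1$ to $-\beta_1$. The weight of a character of $N$ is orthogonal to $\beta_1$ and to the roots of $\mathfrak s$. Outside the family $D(2,1;\alpha)$, which includes $\mathfrak{osp}(4|2)$, it is therefore a multiple of $\beta_1$, and hence zero by invariance. For that family it is zero because the Weyl group element $-1$ normalizes $T$. So $\widehat N=\mathbb Z/2$.

**The case $d\ge2$.** Here $\mathfrak g$ is of type A or $\mathfrak{osp}$. After applying $\Omega$ and $\Pi$, we may assume $M|_N=\chi\oplus(\text{projective})$. We must show that $\chi$ extends to $G$.

For $0\neq y\in\mathfrak f_{\bar1}$, the centralizer of $y$ acts on the line $DS_yM$, and its intersection with $N$ acts through $\chi$. This has two consequences:

* (a) If $e_{\pm\gamma}$ are odd root vectors commuting with $e_1$, then $d\chi([e_\gamma,e_{-\gamma}])=0$.
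* (b) The character $\chi$ is trivial on every element of $N_0$ that lies in a connected semisimple subgroup of $G_0$ fixing some such $y$.

Write $d\chi=\sum a_i\varepsilon_i+\sum b_j\delta_j$.

In type A, take $m\ge n$. The relation $d\chi(h_i)=0$ gives $b_i=-a_i$ for $i\le n$. Invariance under simultaneous permutations gives $a_1=\dots=a_n$. For $i>n$, applying (a) to $\varepsilon_i-\delta_2$ gives $a_i=a_2$. So $d\chi$ is a multiple of the supertrace.

In type $\mathfrak{osp}$, invariance under negating $\varepsilon_i,\delta_i,\varepsilon_j,\delta_j$ simultaneously gives $a_i=b_i=0$ for $i\le d$. Applying (a) to $\varepsilon_j-\delta_2$ or $\varepsilon_2-\delta_j$, for $j>d$, shows that the remaining coefficients vanish.

After twisting by a character of $G$, we may therefore assume that $\chi$ is trivial on the maximal torus. It then factors through $\pi_0(N_0)$. This group is $S_d$ in type A, the Weyl group $D_d$ for $\mathfrak{osp}(2d|2n)$, and $B_d$ for $\mathfrak{osp}(m|2n)$ with $m>2d$. Its generators are represented as follows.

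* The reflection $h_i\leftrightarrow h_j$ is represented in the diagonal $SL_2$ of the corresponding block of type $\mathfrak{gl}(2|2)$. This subgroup fixes $e_i+e_j$.
* In type $\mathfrak{osp}$, the reflection $h_i\leftrightarrow-h_j$ is likewise represented in an $SL_2$ fixing $e_i+f_j$.
* If $m>2d$, the sign change of $h_2$ is represented in the connected semisimple subgroup with Lie algebra $\mathfrak{so}(m-2)\oplus\mathfrak{sp}(2n-2)$. This subgroup fixes $e_1$.

By (b), $\chi$ is trivial. By injectivity of restriction, $M$ is stably trivial. Finally $\widehat G\to\widehat N$ is injective, so Lemma 7.1 shows that there are no further relations. This proves Theorem C. ∎

**The counterexample to [T2].** For $M=k^{2|1}$ we have $M\otimes M^*=k\oplus\mathfrak{sl}(2|1)$. The second summand is typical, hence projective, so $M$ is endotrivial. Since $M|_F=k\oplus(\text{projective})$, a stable isomorphism $M\cong\Omega^a\Pi^b\chi$ would force $a=0$. This is impossible, because $M$ is simple of dimension three.
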